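\documentclass[10pt,leqno,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[totalheight=22 true cm, totalwidth=14 true cm]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\def\beq{\begin{equation}}
\def\eeq{\end{equation}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cO{{\mathcal O}}
\def\cR{{\mathcal R}}
\def\sH{{\mathscr H}}
\def\fS{{\mathfrak S}}
\def\fU{{\mathfrak U}}
\def\fX{{\mathfrak X}}
\def\na{\nabla}
\def\veps{\varepsilon}
\def\ul{\underline}
\def\Spf{{\rm Spf\,}}
\def\dist{{\rm dist}}
\def\cond{{\rm cond}}

\title{Radii of convergence of $p$-adic differential equations in families, and their exact modulus of continuity}
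\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}
\subsection{Dependence of the radius of convergence on the equation}

The solutions of a holomorphic linear differential system on a complex disk converge on the whole disk, however the coefficients are moved. Over a non-archimedean extension $k$ of $\Q_p$ the radius of convergence is a genuine invariant. It varies with the point at which the solutions are expanded, and it also varies with the equation. Is it continuous in both variables together? If the coefficients are changed by $\veps$, how far can it move?

We normalize $|p|=p^{-1}$ and put $\omega=p^{-1/(p-1)}$. Define an increasing homeomorphism $g$ of $[0,\infty)$ by $g(0)=0$ and
\beq\label{defg}
g(\delta)=p^{-m}\log(p^m\delta/\omega),\qquad m\ \text{the least integer $\geq0$ with}\ p^m\delta\geq1 .
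\eeq
One has $g(\delta)\leq\delta$ for all $\delta$, and $g(\delta)\geq\frac{\log p}{p-1}\,\delta$ for $\delta\leq1$.

\begin{exa}\label{jordan}
The radius of convergence of $(1+w)^\lambda$, truncated at $1$, is
\beq\label{kummer}
\exp\big(-g(\dist(\lambda,\Z_p))\big),
\eeq
see \cite[IV.7.3]{DGS}. In higher rank the dependence on the equation is less regular. Let $0<\veps\leq B$, let $\mu\geq1$, and put $\eta=(\veps B^{\mu-1})^{1/\mu}$. Take $k$ algebraically closed with $|k^\times|=\R_{>0}$. Choose $b$ with $|b|=B$, and $\lambda$ with $|\lambda|=\dist(\zeta\lambda,\Z_p)=\eta$ for every $\mu$-th root of unity $\zeta$; this is possible because the residue field is infinite. Let $J(a)$ be the $\mu\times\mu$ matrix with $b$ on the superdiagonal, $a$ in the lower left corner, and $0$ elsewhere. On the circle $|T|=1$ consider
$$T\,\frac{dy}{dT}=J(a)\,y .$$
A solution matrix at $x$ is $(1+w)^{J(a)}$, where $w=T/T(x)-1$. For $a=0$ it is a polynomial in $\log(1+w)$, so it converges for $|w|<1$. For $a=\lambda^\mu/b^{\mu-1}$ we have $|a|=\veps$, the eigenvalues of $J(a)$ are the $\zeta\lambda$, and every non-zero solution has radius of convergence $e^{-g(\eta)}$. We will show that no perturbation of size $\veps$, among systems of rank $\mu$ bounded by $B$, has a greater effect.
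\end{exa}

For a fixed equation on a curve, the variation of the radius is well understood. Christol and Dwork \cite{CD} proved continuity along the skeleton of an annulus. Baldassarri \cite[Thm.~0.1.7]{Ba} proved it on a whole compact curve, and conjectured it on the generic fiber of any nondegenerate polystable formal scheme \cite[Conj.~0.1.5]{Ba}. Pulita \cite{Pu}, Poineau and Pulita \cite{PP}, and Kedlaya \cite{Ke2} showed that on a curve all the radii, and not only the smallest, are continuous and controlled by a locally finite graph. In several variables, Baldassarri and Di Vizio \cite{BDV} obtained upper semicontinuity results, and Kedlaya and Xiao \cite{KX} described the variation along the skeleton of a polyannulus.

The closest earlier results on a varying equation concern a fixed generic point. Azzouz \cite{Az2} proved that, if a sequence of connections converges at a point of type (2) or (3) of a curve, then the spectral radii at that point converge, and the non-solvable ones are eventually constant. Abe and Yu \cite[\S1.2.1, \S6.1]{AY}, building on joint work quoted there, show that the smallest generic radius of a family of connections is continuous on the parameter space. In this paper the point and the equation move together, all the radii are considered, and the best modulus of continuity is determined.

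\smallskip
Let $X\to S$ be a \emph{polystable family} (\S\ref{families}) over an arbitrary $k$-analytic space $S$. Two examples are a family of smooth curves with a relative semistable model, and a product $\fX_\eta\times S$ with $\fX$ nondegenerate polystable of any dimension. After extension of scalars, each $x\in X$ is the center of a canonical open unit polydisk $D(x,1^-)$ in its fiber, with normalized coordinates $w_1,\dots,w_d$. Let ${\bf MIC}(X/S)$ be the category of locally free $\cO_X$-modules of finite rank with an integrable connection relative to $S$. The \emph{normalized radii of convergence} of an object $(\cF,\na)$ of rank $\mu$ are
$$\cR_i(x)=\sup\{\rho\in(0,1] : \dim \cF^\na(D(x,\rho^-))\geq\mu-i+1\},\qquad i=1,\dots,\mu .$$
Thus $\cR=\cR_1$ is, fiber by fiber, the function studied in \cite{Ba}. The \emph{radius} $r(x)\in[0,1]$ of the point $x$ is the supremum of the $\rho$ such that all of $D(x,\rho^-)$ projects to $x$. The numbers $\min(\cR_i(x),r(x))$ are the \emph{spectral radii} at $x$.

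We call a positive function $\varphi$ on a subset of an affinoid space \emph{piecewise monomial} if
$$\log\varphi=\Psi\big(\log\max(|a_1|,c),\dots,\log\max(|a_N|,c)\big),$$
where $c>0$, the $a_j$ are analytic functions, and $\Psi$ is continuous and piecewise affine, with finitely many pieces and rational slopes. On $X$ this is to be understood after pull-back to the affinoid charts of \S\ref{families}.

Our main results are the following two theorems.

\begin{thm}\label{mainA}
Let $X\to S$ be a polystable family and $(\cF,\na)$ an object of ${\bf MIC}(X/S)$.
\begin{enumerate}
\item The function $\cR$ is continuous on $X$. On each chart, $-\log\cR$ is a uniform limit of functions $\max(0,q_1\log|a_1|+c_1,\dots,q_N\log|a_N|+c_N)$, with $a_j$ analytic, $q_j\in\Q_{>0}$ and $c_j\in\R$.
\item Let $x\in X$ with $r(x)>0$, and let $1\leq i\leq\mu$. The function $y\mapsto\min(\cR_i(y),\rho)$ on $X$ is continuous at $x$ if $0<\rho\leq r(x)$. It is piecewise monomial in a neighborhood of $x$ if $0<\rho<r(x)$.
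\end{enumerate}
\end{thm}

When $S$ is a point, part 1 is the conjecture of \cite{Ba} over $k$; no formal model of $\cF$ is required. Both ranges in part 2 are best possible (\S\ref{optimal}). In particular the Hermite equation shows that in a family $\cR_2$ may be neither upper nor lower semicontinuous.

\begin{thm}\label{mainB}
Let $(\cF,\na)$ and $(\cF',\na')$ be objects of ${\bf MIC}(X/S)$ of rank $\mu$, with radii $\cR_i$ and $\cR'_i$, and let $x\in X$. Suppose that on $D(x,1^-)$ they are given by systems $\partial y/\partial w_l=G_ly$ and $\partial y/\partial w_l=G'_ly$ satisfying, in the supremum norm,
$$|G_l|,\ |G'_l|\leq B,\qquad |G_l-G_l'|\leq\veps\leq B\qquad(l=1,\dots,d).$$
Put $\eta=(\veps B^{\mu-1})^{1/\mu}$. Then
\beq\label{modulus}
|\log\cR(x)-\log\cR'(x)|\leq g(\eta),
\eeq
and, for every $i$,
\beq\label{modulus2}
\min\big(\cR_i(x),\,r(x)e^{-g(\eta)}\big)=\min\big(\cR'_i(x),\,r(x)e^{-g(\eta)}\big).
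\eeq
For every $p$, $\mu$, $B$ and $\veps$, the number $g(\eta)$ is the smallest for which either assertion holds in general.
\end{thm}

So $\log \cR$, and the logarithms of all the spectral radii when $r(x)>0$, are H\"older continuous functions of the connection with exact exponent $1/\mu$. The bound $(\veps B^{\mu-1})^{1/\mu}$ holds uniformly in $p$, $X$ and $x$. Moreover the radii below $r(x)e^{-g(\eta)}$ do not move at all.

\subsection{Method and description of contents}

In section \ref{radii} we construct the polydisks $D(x,1^-)$ and reduce everything to a family of ordinary differential systems on the unit disk. Restriction to a generic line is a device of Dwork, also used in \cite{BDV}. Section \ref{review} states the classical one-variable results that we use.

The core of the paper is section \ref{circle}. Write the intrinsic radii of a system on a circle as $e^{-g(\delta_i)}$. Kedlaya \cite[\S2.2]{Ke2} points out an analogy between radii and eigenvalues. We show that the $\delta_i$ obey precisely the perturbation bounds of the absolute values of the eigenvalues of a $\mu\times\mu$ matrix. The main estimate is that the inverse of $t\,d/dt+C$ has norm at most $|C|^{\mu-1}/(\delta_1\cdots\delta_\mu)$. It is a sharp quantitative form of the bijectivity statement \cite[Cor.~10.6.3]{Ke}. It leads to a closed formula for the radii, truncated below $1$, in terms of one finite determinant. We call this a Hill determinant, by analogy with periodic differential equations.

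Twisting by $t^\lambda$, and the relation of $g$ to the spectrum of $t\,d/dt+C$, appear in the work of Azzouz \cite{Az1,Az2}. Iterated direct images by Frobenius are used to compute radii in \cite[Ch.~10]{Ke} and \cite{Pu2}. What is gained here is that no cyclic vector has to be chosen, and that the number of iterations is bounded in advance. The formula therefore makes sense in families. The two theorems are deduced in section \ref{conclusion}.

Throughout, analytic spaces are separated Berkovich spaces, fields are complete extensions of $\Q_p$, and the norm of a vector or matrix is the largest absolute value of an entry. As in the main theorem of \cite{Ba}, residue characteristic zero is not considered.

\section{Normalized radii of convergence in a family}\label{radii}

\subsection{Polystable families}\label{families}

Let $\fX\to\fS$ be a polystable morphism \cite{Be} of quasi-compact separated formal schemes of finite presentation over $k^\circ$. Thus $\fX$ has an \'etale covering by affine formal schemes $\fU$, each of them \'etale over a fiber product, over an open $\Spf A\subset\fS$, of formal schemes
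$$\Spf A\{T_0,\dots,T_m\}/(T_0\cdots T_m-a),\qquad m\geq 1,\ a\in A .$$
Let $S\to\fS_\eta$ be a morphism of $k$-analytic spaces such that the functions $a$ have no zero on the parts of $S$ where they are defined. We call $X=\fX_\eta\times_{\fS_\eta}S\to S$ a \emph{polystable family}.

A \emph{chart} is an affinoid space $U=\fU_\eta\times_{\fS_\eta}S_0$, where $S_0$ is an affinoid domain of $S$ lying over $(\Spf A)_\eta$. The functions $T_j$, $j\geq1$, of all the factors are renumbered $T_1,\dots,T_d$. They are invertible on $U$ and form \'etale coordinates relative to $S$.

Let $x\in X$ and let $K$ be an algebraically closed extension of $\sH(x)$. Then $x$ defines a rational point of the generic fiber of $\fX\times_\fS\Spf K^\circ$. Let $\Omega$ be its residue class, and put
$$D(x,1^-)=\{y\in\Omega:\ |f(y)-f(x)|<|f(x)|\ \text{for all}\ f\in\cO(\Omega)^\times\}.$$

\begin{lemma}
The point $x$ lifts to a chart, and the functions $w_l=T_l/T_l(x)-1$ identify $D(x,1^-)$ with the open unit polydisk.
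\end{lemma}
\begin{proof}
The lift exists by Hensel's lemma. An \'etale morphism of formal schemes induces isomorphisms between residue classes of rational points \cite[Lemma 4.4]{Be}. So we may assume that $\fX$ is the above fiber product. On the polydisk $\max|w_l|<1$ every $T_j$, including the functions $T_0$, has constant reduction. Hence this polydisk lies in $\Omega$. An invertible function $f$ on an open polydisk satisfies $|f(y)-f(0)|<|f(0)|$, so the polydisk lies in $D(x,1^-)$. Taking $f=T_l$ gives the other inclusion.
\end{proof}

For curves this is the disk $D_\fX(x,1^-)$ of \cite{Ba}, and in general it makes explicit the polydisk considered there. An automorphism of the open unit polydisk fixing the origin preserves $\max|w_l|$. So the polydisks $D(x,\rho^-)$ do not depend on the chart.

The dimension of $\cF^\na(D(x,\rho^-))$ does not depend on $K$. Indeed, a formal horizontal section over an extension $L$ is a finite sum $\sum c_jy_j$, where the $y_j$ are formal horizontal sections over $K$ and the $c_j\in L$ are linearly independent over $K$. Linear forms on $\sum Kc_j$ are bounded, so the sum converges on a polydisk if and only if every $y_j$ does.

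The functions $\cR_i$ and $r$ are unchanged by pull-back to a chart. For $r$ this holds because polydisks are connected and the fibers of $U\to X$ are finite. Finitely many charts map onto a neighborhood of a given point of $X$, and this map is closed, by compactness. Hence a function on $X$ is continuous at $x$ as soon as its pull-backs to charts are continuous at all points above $x$. We may therefore work on a chart.

\subsection{Restriction to the generic line}\label{line}

Let $M$ be a differential module on the open unit disk, with coordinate $t$. We write $R_1(M)\leq R_2(M)\leq\cdots$ for its radii of convergence at $0$, defined as above. Radii at other points are defined by translation.

Fix a chart $U$ and $x\in U$. Let $L$ be the completion of $K(u_1,\dots,u_d)$ for the Gauss norm. Let $\cF_{[x]}$ be the pull-back of $(\cF,\na)$ to the open unit disk over $L$ by the map $t\mapsto w=ut$. We write $\cF\oplus\cG=\cO_U^N$, and we equip the projective module $\cG$ with any relative connection, integrable or not.

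\begin{lemma}\label{genline}
For every $i$, $\cR_i(x)=R_i(\cF_{[x]})$.
\end{lemma}
\begin{proof}
Let $Y(w)=\sum Y_\alpha w^\alpha$ be an $N\times\mu$ matrix whose columns form a basis of the formal horizontal sections of $\cF$ at $x$. Then $\partial Y/\partial w_l=G_lY$, with $G_l$ analytic on $D(x,1^-)$. Let $V$ be the space of $v\in L^\mu$ such that $Y(ut)v$ converges for $|t|<\rho$. Clearly $\dim V\geq\dim\cF^\na(D(x,\rho^-))$.

Write $\partial_l=\partial/\partial u_l$. The operators $\partial^\alpha/\alpha!$ have norm at most $1$ on $L$. The identity
$$Y(ut)\,\partial_lv=\partial_l\big(Y(ut)v\big)-tG_l(ut)\,Y(ut)v$$
shows that $V$ is stable under the $\partial_l$. Hence the vectors $v$ of its reduced echelon basis are killed by the $\partial_l$. For such a $v$, applying $\partial^\alpha/\alpha!$ to the coefficient of $t^{|\alpha|}$ in $Y(ut)v$ gives $Y_\alpha v$. So $Y(w)v$ converges on the polydisk of radius $\rho$ over $L$. Invariance under extension of scalars gives the opposite inequality.
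\end{proof}

We now put these lines in one family of free modules. Let $Z$ be the product of $U$ and the closed unit polydisk with coordinates $u_1,\dots,u_d$. Let $\sigma:U\to Z$ be the continuous section defined by
\beq\label{sigma}
\Big|\Big(\sum a_\beta u^\beta\Big)(\sigma(x))\Big|=\max_\beta|a_\beta(x)| .
\eeq
Put $\theta_l=T_l\,\partial/\partial T_l$ and, for $f\in\cO(U)$,
$$f^\sharp=\sum_\alpha\binom{\theta}{\alpha}(f)\,(ut)^\alpha\in\cO(Z)[[t]].$$
At a point $(x,u)$ of $Z$ this series is the restriction of $f$ to the line $w=ut$ in $D(x,1^-)$. So its coefficients are bounded by $\sup_U|f|$.

Let $\theta_ly=P_ly$ be the equations of the horizontal sections of $\cF\oplus\cG$, and let $Q$ be the projector onto $\cG$. Choose $\Lambda\in k$ with $|\Lambda|>B_0:=\max(1,\max_l\sup_U|P_l|)$, and put
$$G=\sum_l\frac{u_l}{1+u_lt}\,P_l^\sharp+\Lambda Q^\sharp .$$
The coefficients of $G$ are uniformly bounded on $Z$. For $z\in Z$ let $M_z$ be the system $dy/dt=Gy$ on the open unit disk over $\sH(z)$.

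\begin{prop}\label{reduction}
Let $x\in U$.
\begin{enumerate}
\item For $i=1,\dots,\mu$ one has $\cR_i(x)=R_{N-\mu+i}(M_{\sigma(x)})$.
\item Let $t_0$ be an element of an extension of $L$ with $|t_0|<r(x)$. The radii of $M_{\sigma(x)}$ at $t_0$ equal its radii at $0$. The same holds for $\cF_{[x]}$.
\end{enumerate}
\end{prop}
\begin{proof}
The system $M_{\sigma(x)}$ is the direct sum of $\cF_{[x]}$ and of the restriction of $\cG$ twisted by $\exp(\Lambda t)$. For a solution of the untwisted system, $|y^{(m)}(0)|\leq B_0^m|y(0)|$. So the untwisted system has an invertible solution matrix on $|t|<\omega/B_0$. It follows that every non-zero solution of the twisted summand has radius exactly $\omega/|\Lambda|$, which is less than the radii of $\cF_{[x]}$. With lemma \ref{genline} this proves 1.

Let $y$ be the point $w=ut_0$ of $D(x,1^-)$, and let $u'_l=u_l/(1+u_lt_0)$. We have
$$T_l(x)\big(1+u_l(t_0+t)\big)=T_l(y)(1+u'_lt).$$
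So the translate of $M_{\sigma(x)}$ by $t_0$, with its two summands, is the system attached to the point $(y,u')$ of $Z$. It suffices to show that this point lies over $\sigma(x)$. Every $a\in\cO(U)$ has constant absolute value on $D(x,r(x)^-)$. Hence either $a(y)=a(x)=0$, or $|a(y)-a(x)|<|a(x)|$. As $|u'_l-u_l|<1$, we obtain $|\sum a_\beta(y)u'^\beta|=\max|a_\beta(x)|$, as required.
\end{proof}

\section{Differential systems in one variable: review of classical results}\label{review}

The results recalled here are due to Dwork, Robba, Young \cite{Yo}, Christol and Dwork \cite{CD}, and Kedlaya. We quote them from \cite{Ke}.

\subsection{Over a circle}

Let $F$ be the completion of $K(t)$ for the Gauss norm of radius $\rho$, and let $\theta=t\,d/dt$. Let $(V,\Theta)$ be a differential module of dimension $\mu$ over $(F,\theta)$. If $V$ is irreducible, its intrinsic radius is $\omega/\rho$ divided by the spectral radius of $t^{-1}\Theta$. In general, the \emph{intrinsic radii} $0<s_1\leq\dots\leq s_\mu\leq1$ of $V$ are those of its Jordan--H\"older factors, each repeated according to its dimension. We define the \emph{amplitudes} $\delta_1\geq\dots\geq\delta_\mu\geq0$ by
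$$s_i=e^{-g(\delta_i)}.$$
Let $F_n$ be the closure of $K(t^{p^n})$ in $F$. The elements $1,t,\dots,t^{p^n-1}$ form an orthogonal basis of $F$ over $F_n$, and $\theta$ has norm $p^{-n}$ on $F_n$.

\begin{itemize}
\item[(A)] \cite[Thm.~11.9.2]{Ke} The numbers $\rho s_i$ are the radii of convergence, truncated at $\rho$, of the solutions at a generic point of absolute value $\rho$. They are invariant under extension of $K$.
\item[(B)] \cite[Lemma 6.2.8]{Ke} If $V$ is irreducible, $V'$ has dimension $1$, and their intrinsic radii differ, then the intrinsic radius of $V\otimes V'$ is the smaller of the two. By \eqref{kummer}, if $\lambda\in K^\times$ and $|\lambda|\notin p^\Z\cup\{\delta_1,\dots,\delta_\mu\}$, the amplitudes of $(V,\Theta+\lambda)$ are therefore the $\max(\delta_i,|\lambda|)$.
\item[(C)] \cite[Cor.~6.5.4]{Ke} Let $v$ be a cyclic vector, with $\Theta^\mu v+\sum_{j<\mu}a_j\Theta^jv=0$. Let $\lambda_i$ be the roots of $\lambda^\mu+\sum a_j\lambda^j$, ordered by decreasing absolute value. Then $\max(\delta_i,1)=\max(|\lambda_i|,1)$. (The reference uses $d/dt$. Passing to $\theta$ replaces $\lambda^j$ by $\lambda(\lambda-1)\cdots(\lambda-j+1)$, which does not affect Gauss norms of radius $\geq1$.)
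\item[(D)] \cite[Thm.~10.5.1]{Ke} Regard $V$ as a module over $F_1$, with variable $t^p$ and operator $\Theta/p$. Then each intrinsic radius $s>\omega$ is replaced by $s^p$ and $p-1$ copies of $\omega^p$. Each $s\leq\omega$ is replaced by $p$ copies of $s/p$.
\item[(E)] \cite[Thm.~10.4.2]{Ke} If $s_1>\omega$, then $V=F\otimes_{F_1}W$ for a differential module $W$ over $F_1$ whose smallest intrinsic radius is $s_1^p$.
\end{itemize}

It is convenient to keep the derivation $\theta$ on all the fields $F_n$. If $(W,\Theta)$ is a module over $(F_n,\theta)$, we define its amplitudes to be $p^{-n}$ times those of $(W,\Theta/p^n)$ for the variable $t^{p^n}$. We have $g(p\delta)=p\,g(\delta)$ for $\delta\leq1$, and $g(p\delta)=g(\delta)+\log p$ for $\delta\geq1$. So the last three statements take the following form.

\begin{itemize}
\item[(C$'$)] For a cyclic vector of $W$, one has $\max(\delta_i,p^{-n})=\max(|\lambda_i|,p^{-n})$.
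\item[(D$'$)] Restriction of scalars from $F_n$ to $F_m$, $m\geq n$, replaces each amplitude $\delta$ by the numbers $\max(\delta,|j|)$, for $j\in p^n\Z$ and $0\leq j<p^m$.
\item[(E$'$)] If $W$ is irreducible of amplitude $\delta<p^{-n}$, it comes by extension of scalars from an irreducible module over $F_{n+1}$ of amplitude $\delta$.
\end{itemize}
Finally we note that
\beq\label{average}
g(\delta)+\log\omega=p^{-n}\sum_{0\leq j<p^n}\log\max(\delta,|j|)\qquad(\delta\geq p^{-n}).
\eeq
Indeed both sides equal $\log\delta$ for $\delta\geq1$, and for $1\leq m\leq n$ both have slope $p^{-m}$ in $\log\delta$ on $[p^{-m},p^{1-m}]$.

\subsection{Over a disk}

Let $M$ be a differential module of rank $\mu$ on the open disk of radius $\beta\leq1$. For $\rho<\beta$, let $s_i(M,\rho)$ be its intrinsic radii on the circle $|t|=\rho$, and put $R_i(M,\rho)=\rho\,s_i(M,\rho)$. Note that $s_1(M,\rho)=1$ for $\rho<R_1(M)$.

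\begin{itemize}
\item[(F)] \cite[Thm.~9.6.1]{Ke} $R_1(M)\geq R_1(M,\rho)$.
\item[(G)] \cite[Thm.~11.3.2]{Ke} For each $i$, $\sum_{j\leq i}\log R_j(M,\rho)$ is a continuous, concave, piecewise affine function of $\log\rho$, with slopes in $\frac1{\mu!}\Z$.
\item[(H)] \cite[Thm.~12.4.1]{Ke} Suppose that, for some $i<\mu$ and some $\alpha<\beta$, this function is constant on $[\alpha,\beta)$ and $R_i(M,\rho)<R_{i+1}(M,\rho)$ there. Then $M=M'\oplus M''$, where for $\rho\in[\alpha,\beta)$ the summand $M'$ carries the first $i$ of the radii $R_j(M,\rho)$ and $M''$ carries the others.
\end{itemize}

\section{Perturbation theory over a circle}\label{circle}

In this section $V=F^\mu$ and $\Theta=\theta+C$, where $C\in M_\mu(F)$. We put
$$\kappa(C)=\inf_{v\neq0}|\Theta v|/|v| .$$
By the ultrametric inequality,
\beq\label{stable}
\kappa(C')=\kappa(C)\quad\text{if}\quad|C'-C|<\kappa(C).
\eeq
Let $A_n$ be the matrix of $\Theta$ in the $F_n$-basis $(t^je_i)$, $0\leq j<p^n$, of $V$. The $n$-th \emph{Hill determinant} is
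$$\chi_n(\lambda)=\det(\lambda+A_n)\in F_n[\lambda].$$
For a polynomial in $\lambda$, $|\cdot|_r$ denotes the Gauss norm of radius $r$.

In the proofs we may extend $K$ and rescale $t$. So we assume that $|K^\times|=\R_{>0}$ and $\rho=1$. ``For almost all $\lambda$'' means for all $\lambda\in K$ with $|\lambda|$ outside a countable set. A basis defines the norm for which it is orthonormal. A change of basis $H$ replaces $C$ by $H^{-1}CH+H^{-1}\theta(H)$.

\subsection{Hill determinants}

The first lemma is a variant of \cite[Thm.~6.7.4]{Ke}.

\begin{lemma}\label{det}
Let $W$ be a module over $F_n$ with all amplitudes $>p^{-n}$, and let $A$ be its matrix in any basis. There is a matrix $E$ with $|E|\leq p^{-n}$ such that $|\det(A+E)|$ is the product of the amplitudes.
\end{lemma}
\begin{proof}
Suppose first that $W$ is irreducible of amplitude $\delta$. Take $v\neq0$, and $c\in K$ with $|c|=\delta$. By (C$'$), the matrix in the basis $(c^{-j}\Theta^jv)$ is $c$ times an element of $GL(F_n^\circ)$. In general, lift such bases of the Jordan--H\"older factors, and multiply the blocks by constants so that the off-diagonal blocks have norm $\leq p^{-n}$. We obtain a basis $\ul e^0$ whose matrix $A^0$ has the property that $|\det(A^0+E^0)|$ is the product of the amplitudes whenever $|E^0|\leq p^{-n}$.

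Let $\ul e$ be the given basis. By the theory of elementary divisors, $\ul e\,H=\ul e^0H^0\Delta$, with $H,H^0\in GL(F_n^\circ)$ and $\Delta$ diagonal with entries in $K^\times$. Since $\theta(\Delta)=0$, the matrices $A+\theta(H)H^{-1}$ and $A^0+\theta(H^0)(H^0)^{-1}$ are conjugate. Take $E=\theta(H)H^{-1}$.
\end{proof}

\begin{lemma}\label{height}
Suppose $\kappa(C)>p^{-n}$. Then $\Theta$ is bijective and $|A_n^{-1}|=1/\kappa(C)$. If also $\delta_\mu>p^{-n}$, then
$$\sum_i g(\delta_i)=p^{-n}\log|\det A_n|-\mu\log\omega .$$
\end{lemma}
\begin{proof}
On $V=F_n^{\mu p^n}$ the operator $\Theta-A_n$ has norm $p^{-n}$. So $|A_nv|=|\Theta v|$ for all $v$, and $A_n$ is invertible with $|A_n^{-1}|=1/\kappa(C)<p^n$. A geometric series then inverts $\Theta$. Also $|\det(A_n+E)|=|\det A_n|$ for $|E|\leq p^{-n}$. If $\delta_\mu>p^{-n}$, lemma \ref{det} and (D$'$) give
$$|\det A_n|=\prod_i\ \prod_{0\leq j<p^n}\max(\delta_i,|j|),$$
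and we conclude by \eqref{average}.
\end{proof}

\begin{lemma}\label{compare}
Let $C$ and $C'$ have amplitudes $\delta_i$ and $\delta'_i$, and let $r_0\geq0$. Suppose that $\kappa(C+\lambda)>|C-C'|$ for almost all $\lambda$ with $|\lambda|>r_0$. Then $\max(\delta_i,r_0)=\max(\delta'_i,r_0)$ for all $i$.
\end{lemma}
\begin{proof}
For such a $\lambda$, choose $n$ with $p^{-n}<\min(\kappa(C+\lambda),|\lambda|)$. We have
$$|A_n-A'_n|\leq|C-C'|<|(A_n+\lambda)^{-1}|^{-1},$$
so $|\det(A_n+\lambda)|=|\det(A'_n+\lambda)|$. By \eqref{stable}, (B) and lemma \ref{height},
$$\sum_i\max(g(\delta_i),h)=\sum_i\max(g(\delta'_i),h)$$
for $h=g(|\lambda|)$ and almost all $\lambda$ with $|\lambda|>r_0$. By continuity this holds for all $h\geq g(r_0)$. The right derivative of the left side counts the indices with $g(\delta_i)\leq h$, and the lemma follows.
\end{proof}

\begin{cor}\label{trivial}
One has $\delta_1\leq|C|$.
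\end{cor}
\begin{proof}
For the zero matrix the amplitudes vanish and $A_n$ is diagonal with integer entries. If $\lambda\neq 0$ and $|\lambda|\notin p^\Z$, then $|j+\lambda|\geq|\lambda|$ for all $j\in\Z$. Taking $p^{-n}<|\lambda|$, we get $\kappa(\lambda)\geq|\lambda|$. Now apply lemma \ref{compare} to $0$ and $C$, with $r_0=|C|$.
\end{proof}

\subsection{The main estimate}

\begin{thm}\label{estimate}
If $|C|\leq B$, with $B>0$, then $\kappa(C)\geq\delta_1\cdots\delta_\mu/B^{\mu-1}$.
\end{thm}

We need three lemmas. In the first two, the point is that certain changes of basis preserve a bound on the matrix, even when that bound is smaller than $|\theta|=1$.

\begin{lemma}\label{blocks}
\begin{enumerate}
\item Let $W\subset V$ be an $F$-subspace. There is an orthonormal basis of $V$, beginning with a basis of $W$, in which the matrix $\left(\begin{smallmatrix}C_{11}&C_{12}\\ C_{21}&C_{22}\end{smallmatrix}\right)$ satisfies $|C_{11}|,|C_{12}|,|C_{22}|\leq|C|$. The norm $|C_{21}|$ is that of the $F$-linear map $W\to V/W$ induced by $\Theta$.
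\item Let $C$ be a block matrix with $C_{21}=0$, and put $\kappa_j=\kappa(C_{jj})$. Then $\kappa_1,\kappa_2\geq\kappa(C)$. If $\kappa_1,\kappa_2>0$, then
$$\kappa(C)^{-1}\leq\max\big(\kappa_1^{-1},\ \kappa_2^{-1},\ |C_{12}|\kappa_1^{-1}\kappa_2^{-1}\big).$$
\end{enumerate}
\end{lemma}
\begin{proof}
After a permutation of the basis, $W$ is the graph of a matrix $P$ with $|P|\leq1$. Take $H=\left(\begin{smallmatrix}1&0\\ P&1\end{smallmatrix}\right)$. The term $H^{-1}\theta(H)$ affects only the lower left block. This proves 1.

In 2, put $\Theta_j=\theta+C_{jj}$. Clearly $\kappa_1\geq\kappa(C)$. If $\kappa(C)>0$, then $\Theta_1$ is bijective by lemma \ref{height}. So for every $v_2$ there is $v_1$ with $\Theta(v_1,v_2)=(0,\Theta_2v_2)$, whence $\kappa_2\geq\kappa(C)$. If $\kappa_1,\kappa_2>0$, the non-zero blocks of $\Theta^{-1}$ are $\Theta_1^{-1}$, $\Theta_2^{-1}$ and $-\Theta_1^{-1}C_{12}\Theta_2^{-1}$.
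\end{proof}

\begin{lemma}\label{gauss}
Let $\ul e$ and $\ul e^0$ be bases of $V$ whose matrices have norm $\leq B$. There are a basis $(f_j)$, orthonormal for the norm of $\ul e$, and constants $c_j\in K^\times$ with $|c_1|\geq\dots\geq|c_\mu|$, such that $(c_jf_j)$ is orthonormal for the norm of $\ul e^0$ and has a matrix of norm $\leq B$.
\end{lemma}
\begin{proof}
Write $\ul e^0=\ul e\,H$, and let $C$ and $C^0$ be the two matrices. Then $\theta(H)=HC^0-CH$, so $|\theta(H)|\leq B|H|$. Permute the bases so that $|H_{11}|=|H|$, and choose $c_1\in K$ with $|c_1|=|H|$. The elements $H_{l1}/H_{11}$, $H_{1l}/H_{11}$ and $(H_{11}/c_1)^{\pm1}$ have norm $\leq1$, and their derivatives have norm $\leq B$. So the row and column operations which bring $H$ to the form ${\rm diag}(c_1,H')$ preserve both norms on $V$, and keep both matrices bounded by $B$. We have $|H'|\leq|c_1|$. The lower right block of the new relation is $\theta(H')=H'C^0_{22}-C_{22}H'$. So we may repeat the process with $H'$.
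\end{proof}

\begin{lemma}\label{good}
If $V$ is irreducible of amplitude $\delta>0$, it has a basis whose matrix $C$ satisfies $|C|\leq\delta\leq\kappa(C)$. We call such a basis \emph{good}.
\end{lemma}
\begin{proof}
Let $n\geq0$ be the least integer with $p^{-n}\leq\delta$. By (E$'$), $V=F\otimes_{F_n}W$ with $W$ irreducible of amplitude $\delta$. Take $0\neq v\in W$, and $c\in K$ with $|c|=\delta$. By (C$'$), the matrix in the basis $(c^{-j}\Theta^jv)$ has norm $\leq\delta$. We use this basis. Since $p^{-n}\leq\delta$, the operator $\Theta$ has norm $\leq\delta$ on $W$.

Regard $W$ as a module over $F_{n+1}$. Its matrix $A$ in an orthonormal basis has norm $\leq\delta$. By (D$'$), all its amplitudes equal $\delta>p^{-n-1}$. Lemma \ref{det} shows that $A/c\in GL(F_{n+1}^\circ)$. Hence $|\Theta w|=\delta|w|$ for all $w\in W$.

Finally, $V$ is the orthogonal sum of the spaces $t^jW$, $0\leq j<p^n$, and $\Theta(t^jw)=t^j(j+\Theta)w$. For $j\neq0$ we have $|j|\geq p^{1-n}>\delta$. So $\kappa(C)\geq\delta$.
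\end{proof}

\begin{proof}[Proof of theorem \ref{estimate}]
We may assume that all $\delta_i>0$. The assertion reads $\kappa(C)\geq B\prod(\delta_i/B)$, and each factor $\delta_i/B$ is $\leq1$ by corollary \ref{trivial}. If $V$ has a proper non-zero submodule, the assertion follows from lemma \ref{blocks} by induction on $\mu$.

So let $V$ be irreducible of amplitude $\delta$, and let $\ul e^0$ be the given basis. For a good basis $\ul e$ write $\ul e^0=\ul e\,H$, and put $\cond(\ul e)=|H|\,|H^{-1}|$. Comparison of the two norms gives $\kappa(C)\geq\delta/\cond(\ul e)$. So it suffices to prove that
\beq\label{condition}
\inf_{\ul e\ \text{good}}\cond(\ul e)\leq(B/\delta)^{\mu-1}.
\eeq
This is clear for $\mu=1$. Let $\mu>1$, and suppose that the infimum is $\gamma^{\mu-1}$ with $\gamma>B/\delta$. Fix $c\in K$ with $1<|c|<\gamma\delta/B$; note that $|c|<\gamma$. We will replace an arbitrary good basis $\ul e$ by a good basis $\ul e'$ with $\cond(\ul e')=\cond(\ul e)/|c|$. This is absurd, because $\cond\geq 1$.

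Take $(f_j)$ and $(c_j)$ as in lemma \ref{gauss}. Then $|c_1/c_\mu|=\cond(\ul e)\geq\gamma^{\mu-1}$, so $|c_i/c_{i+1}|\geq\gamma$ for some $i$. Let $W$ be the span of $f_1,\dots,f_i$. The coefficient of $f_l$ in $\Theta f_j$ has absolute value $\leq B|c_l/c_j|$. Therefore the map $W\to V/W$ induced by $\Theta$ has norm $\leq B/\gamma$ for the norm of $\ul e$. By lemma \ref{blocks} we may change $\ul e$, without changing its norm, so that its first $i$ vectors span $W$ and its matrix has blocks
$$|C_{11}|,\ |C_{12}|,\ |C_{22}|\leq\delta,\qquad|C_{21}|\leq B/\gamma<\delta/|c| .$$
By \eqref{stable}, deleting $C_{21}$ leaves $\kappa\geq\delta$. So $\kappa(C_{11}),\kappa(C_{22})\geq\delta$, by lemma \ref{blocks}.

Let $\ul e'$ be obtained by multiplying the first $i$ vectors by $c$. Its matrix is
$$C'=\begin{pmatrix}C_{11}&c^{-1}C_{12}\\ c\,C_{21}&C_{22}\end{pmatrix},$$
and $|C'|\leq\delta$. Its upper triangular part has $\kappa\geq\delta$ by lemma \ref{blocks}, and $|c\,C_{21}|<\delta$. So $\ul e'$ is good, by \eqref{stable}.

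If $\mathcal L$ is the unit ball for $\ul e$, the unit ball for $\ul e'$ is $\mathcal L+c(\mathcal L\cap W)$. It has the basis $cf_1,\dots,cf_i,f_{i+1},\dots,f_\mu$. Since $|c|<|c_i/c_{i+1}|$, we get $\cond(\ul e')=|c_1/c_\mu|/|c|$. This proves \eqref{condition}.
\end{proof}

\subsection{Stability of the radii, and a closed formula}

Suppose $|C|\leq B$. By (B) and theorem \ref{estimate}, for almost all $\lambda$,
\beq\label{resolvent}
\kappa(C+\lambda)\geq\frac{\prod_i\max(\delta_i,|\lambda|)}{\max(B,|\lambda|)^{\mu-1}} .
\eeq

\begin{thm}\label{perturb}
Let $|C|\leq B$ and $|C-C'|\leq\veps\leq B$, and put $\eta=(\veps B^{\mu-1})^{1/\mu}$. Then, for all $i$,
$$\max(\delta_i,\eta)=\max(\delta'_i,\eta),\qquad\text{that is,}\qquad\min(s_i,e^{-g(\eta)})=\min(s'_i,e^{-g(\eta)}).$$
The same holds with $\eta$ replaced by any $r_0\geq0$ such that $\prod_i\max(\delta_i,r_0)>\veps B^{\mu-1}$.
\end{thm}
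\begin{proof}
For $|\lambda|>\eta$, and likewise for $|\lambda|>r_0$, the right side of \eqref{resolvent} exceeds $\veps$. Apply lemma \ref{compare}.
\end{proof}

\begin{thm}\label{hill}
Let $|C|\leq B$, $0<r\leq B$, and $p^{-n}<r^\mu/B^{\mu-1}$. Then
$$\sum_i\max\big(-\log s_i,\ g(r)\big)=p^{-n}\log|\chi_n|_r-\mu\log\omega .$$
\end{thm}
\begin{proof}
Both sides are continuous in $r$, so we may discard countably many values of $r$. Take $\lambda\in K$ with $|\lambda|=r$. Then $|\chi_n(\lambda)|=|\chi_n|_r$, and $\kappa(C+\lambda)>p^{-n}$ by \eqref{resolvent}. The amplitudes of $C+\lambda$ are $\max(\delta_i,r)>p^{-n}$. Apply lemma \ref{height} to $C+\lambda$.
\end{proof}

\section{Continuity, piecewise monomiality and the modulus of continuity}\label{conclusion}

\subsection{Families of systems on a disk}

Let $Z$ be an affinoid space and $G=\sum_{m\geq0}G_mt^m$, where $G_m\in M_\mu(\cO(Z))$. Suppose that $|G_m(z)|\leq B$ for all $m$ and $z$, with $B\geq1$. Let $M_z$ be the system $dy/dt=Gy$ over $\sH(z)$. We write $R_i(z)$, $s_i(z,\rho)$ and $R_i(z,\rho)$ for its radii.

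On each circle, $M_z$ corresponds to the operator $\Theta=\theta-tG$. The matrix $A_n$ has entries in $\cO(Z)[[t^{p^n}]]$, and it is triangular modulo $t^{p^n}$. So the Hill determinants for all $z$ and $\rho$ are specializations of one series
$$\chi_n=\sum_{m\geq0}c_m(\lambda)\,t^{mp^n},\qquad c_m\in\cO(Z)[\lambda],\qquad c_0=\prod_{0\leq j<p^n}(\lambda+j)^\mu .$$
The polynomials $c_m$ have degree $\leq\mu p^n$, and their coefficients are bounded by $B^{\mu p^n}$ on $Z$.

Fix $r_0\in(0,B]$, and choose $n$ with $p^{-n}<r_0^\mu/B^{\mu-1}$. Theorem \ref{hill} and \eqref{average} give, for $r\in[r_0,B]$, $z\in Z$ and $0<\rho<1$,
\beq\label{family}
\sum_i\max\big(-\log s_i(z,\rho),\,g(r)\big)=\mu g(r)+p^{-n}\log\max_{m\geq0}\frac{|c_m(z)|_r\,\rho^{mp^n}}{|c_0|_r}.
\eeq

\begin{prop}\label{generic}
The functions $s_i$ are continuous on $Z\times(0,1)$. For fixed $\rho$ and $c$ in $(0,1)$, the function $\min(s_i(\cdot,\rho),c)$ is piecewise monomial on $Z$.
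\end{prop}
\begin{proof}
Let $\rho$ vary in a compact interval of $(0,1)$. The term $m=0$ of the maximum in \eqref{family} equals $1$. So only finitely many coefficients $a$ of the $c_m$ matter, and each $|a(z)|$ may be replaced by its maximum with a small positive constant. Put $h=g(r)$ and $h_0=g(r_0)$, and denote either side of \eqref{family} by $\Phi(z,\rho,h)$. Then $\Phi$ is a continuous piecewise affine function, with rational slopes, of $h\in[h_0,g(B)]$, of $\log\rho$, and of the logarithms of these truncated absolute values.

Put $f_j=-\log s_j(z,\rho)$. By corollary \ref{trivial}, $f_j\leq g(B)$. We have
$$\sum_{j\leq i}\max(f_j,h_0)=\min_{h_0\leq h\leq g(B)}\big(\Phi(z,\rho,h)-(\mu-i)h\big).$$
Indeed each value on the right is at least the left side, with equality for $h=\max(f_i,h_0)$. Minimizing over a compact interval preserves the class of continuous piecewise affine functions with rational slopes. Taking differences, we see that $\max(f_i,h_0)$ is continuous in $(z,\rho)$, and that $\min(s_i,e^{-h_0})$ is piecewise monomial in $z$. As $h_0$ is arbitrarily small, both assertions follow.
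\end{proof}

\begin{prop}\label{first}
Put
$$\psi(z)=\max\Big(0,\ \sup_{m\geq1}\frac1{mp^n}\log\frac{|c_m(z)|_{r_0}}{|c_0|_{r_0}}\Big).$$
Then $\psi\leq-\log R_1\leq\psi+g(r_0)$ on $Z$. Consequently $-\log R_1$ is a uniform limit of functions of the form described in part 1 of theorem \ref{mainA}.
\end{prop}
\begin{proof}
By \eqref{family}, for $\rho<1$ the inequalities $s_1(z,\rho)\geq e^{-g(r_0)}$ and $\rho\leq e^{-\psi(z)}$ are equivalent. The first holds for every $\rho<R_1(z)$, so $R_1(z)\leq e^{-\psi(z)}$. If $\rho<e^{-\psi(z)}$, then $R_1(z)\geq\rho\,e^{-g(r_0)}$ by (F). This proves the two bounds. The $m$-th term in the definition of $\psi$ is at most a constant times $1/m$, uniformly on $Z$. So $\psi$ is the uniform limit of the corresponding finite maxima. Finally let $r_0\to0$.
\end{proof}

\begin{prop}\label{higher}
Let $z_0\in Z$ and $0<\rho_0\leq1$. Assume that
\beq\label{constant}
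R_i(z_0,\tau)=\min(R_i(z_0),\tau)\qquad\text{for all $i$ and all $\tau<\rho_0$}.
\eeq
Then for every $\rho\in(0,\rho_0)$ there are $\alpha\in(\rho,\rho_0)$ and a neighborhood of $z_0$ on which
$$\min(R_i(z),\rho)=\min(R_i(z,\alpha),\rho)\qquad(i=1,\dots,\mu).$$
\end{prop}
\begin{proof}
Increasing $\rho$, we may assume that $R_j(z_0)<\rho<\rho_0\leq R_{j+1}(z_0)$ for some $j\in\{0,\dots,\mu\}$; conditions on the indices $0$ and $\mu+1$ are void. Choose a compact interval $I\subset(\rho,\rho_0)$, and $\alpha<\beta$ in its interior. By proposition \ref{generic}, $R_i(z,\cdot)$ tends to $R_i(z_0,\cdot)$ uniformly on $I$ as $z\to z_0$. So for $z$ near $z_0$ we have $R_j(z,\tau)<\rho<R_{j+1}(z,\tau)$ for $\tau\in I$.

For $i\leq j$, the function $\sum_{l\leq i}\log R_l(z,\tau)$ is uniformly close to a constant on $I$. By (G), a non-zero slope on $[\alpha,\beta]$ would force slopes of the same sign, of absolute value $\geq1/\mu!$, all the way to one end of $I$. After shrinking the neighborhood this is impossible. So $R_1(z,\cdot),\dots,R_j(z,\cdot)$ are constant on $[\alpha,\beta]$.

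Repeated use of (H) decomposes $M_z$ over the open disk of radius $\beta$. One summand carries the radii $R_i(z,\tau)$, $i>j$. By (F), its solutions at $0$ converge on a disk of radius $>\rho$. For each other summand $M'$, all the radii $R_l(M',\tau)$, $\tau\in[\alpha,\beta)$, equal one constant $c<\rho$. It remains to show that every non-zero solution of $M'$ at $0$ has radius exactly $c$.

By (F) the radius is at least $c$, so $R_1(M',c)=c$. By concavity, $R_1(M',\tau)\geq c$ for $\tau\in[c,\alpha]$. On the other hand $\sum_l\log R_l(M',\tau)$ is concave and equals ${\rm rk}(M')\log c$ on $[\alpha,\beta)$, so it never exceeds this value. Hence $R_l(M',\tau)=c<\tau$ for all $l$ and all $\tau\in(c,\alpha]$. A non-zero solution of radius $>c$ would give an intrinsic radius equal to $1$ on one of these circles, a contradiction.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of theorem \ref{mainA}]
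By \S\ref{families} we may work on a chart $U$. We use the family $(M_z)_{z\in Z}$ of \S\ref{line}. By proposition \ref{reduction}, $\cR_i=R_{N-\mu+i}\circ\sigma$. In \eqref{sigma} the coefficients $a_\beta$ tend to $0$. So composition with $\sigma$ preserves piecewise monomial functions, and also the finite maxima of part 1. Part 1 now follows from proposition \ref{first}.

Let $r(x)>0$. By (A) and part 2 of proposition \ref{reduction}, condition \eqref{constant} holds with $z_0=\sigma(x)$ and $\rho_0=r(x)$. Propositions \ref{higher} and \ref{generic} show that $\min(\cR_i,\rho)$ is piecewise monomial near $x$ for $\rho<r(x)$. In particular it is continuous at $x$. So is its uniform limit $\min(\cR_i,r(x))$.
\end{proof}

\begin{proof}[Proof of theorem \ref{mainB}]
Let $M=\cF_{[x]}$ and $M'=\cF'_{[x]}$. Their matrices are $\sum u_lG_l(ut)$ and $\sum u_lG'_l(ut)$. These are bounded by $B$ and differ by at most $\veps$. By theorem \ref{perturb},
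\beq\label{oncircles}
\min(R_i(M,\rho),\rho e^{-g(\eta)})=\min(R_i(M',\rho),\rho e^{-g(\eta)})\qquad(0<\rho<1).
\eeq
By lemma \ref{genline}, $\cR_i(x)=R_i(M)$ and $\cR'_i(x)=R_i(M')$. If $\rho<\cR'(x)$, then $R_1(M',\rho)=\rho$. So (F) and \eqref{oncircles} give $\cR(x)\geq\rho e^{-g(\eta)}$. Letting $\rho\to\cR'(x)$, and exchanging the two connections, we obtain \eqref{modulus}.

Formula \eqref{modulus2} is trivial if $r(x)=0$. Otherwise, for $\rho<r(x)$, (A) and proposition \ref{reduction} give $R_i(M,\rho)=\min(\cR_i(x),\rho)$, and similarly for $M'$. Substitute in \eqref{oncircles} and let $\rho\to r(x)$.

In example \ref{jordan}, all the radii of one connection are $1$ and all the radii of the other are $e^{-g(\eta)}$, at every point of the circle. At its Gauss point $r(x)=1$. So $g(\eta)$ cannot be lowered in either assertion.
\end{proof}

The same argument shows how far a finite jet of the equation determines the radius.

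\begin{cor}
Let $M$ and $M'$ be systems of rank $\mu$ on the open unit disk, whose matrices are bounded by $B$ and congruent modulo $t^N$, $N\geq2$. Then
$$|\log R_1(M)-\log R_1(M')|\leq(\mu\log N+B)/N .$$
\end{cor}
\begin{proof}
Take $\rho=R_1(M')N^{-\mu/N}$. On the circle $|t|=\rho$ we have $s_1(M',\rho)=1$, and the two matrices differ by at most $BN^{-\mu}$. Theorem \ref{perturb} and (F) give $R_1(M)\geq\rho\,e^{-g(B/N)}\geq\rho\,e^{-B/N}$. Conclude by symmetry.
\end{proof}

The order $(\log N)/N$ is attained by $dy/dt=0$ and $dy/dt=t^Ny$, when $N+1$ is a power of $p$.

\subsection{The two ranges in theorem \ref{mainA} are optimal}\label{optimal}

\begin{exa}
\emph{Continuity can fail for every $\rho>r(x)$.} Let $p$ be odd. Let $X$ be the product of the closed unit disk, with its smooth model and coordinate $T$, and of the closed unit disk $S$ with coordinate $a$. Consider the Hermite equation
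$$\frac{d^2y}{dT^2}=T\frac{dy}{dT}+ay .$$
Its even and odd solutions at $T=0$ are
$$\sum_m\frac{(-2)^mm!}{(2m)!}\binom{-a/2}{m}T^{2m},\qquad\sum_m\frac{(-2)^mm!}{(2m+1)!}\binom{-(a+1)/2}{m}T^{2m+1}.$$
Let $a\in\Z_p$. If $-a\in\N=\{0,1,\dots\}$, one of them is a polynomial. Suppose $-a\notin\N$. For $b\in\Z_p\setminus\N$ the series $f=(1+w)^b$ has radius exactly $1$: if it converged at $w=-1$, the equation $(1+w)f'=bf$ would make $b$ its order of vanishing there. Since $|m!|^{1/m}\to\omega$, both solutions have radius $\omega^{1/2}$. They have no monomial in common, so every non-zero solution has this radius.

Fix $\tau\in[\omega^{1/2},1)$. Let $x_a$ be the maximal point of the disk $|T|\leq\tau$ in the fiber over $a\in\Z_p$. Then $r(x_a)=\tau$, the map $a\mapsto x_a$ is continuous, and $D(x_a,\rho^-)$ is the disk $|T|<\rho$ for $\tau<\rho\leq1$. Hence $\cR_2(x_a)=1$ if $-a\in\N$, and $\cR_2(x_a)\leq\tau$ otherwise. Both sets of parameters are dense in $\Z_p$. So for every $\rho>\tau$ the function $\min(\cR_2,\rho)$ is discontinuous at every point $x_a$.
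\end{exa}

\begin{exa}
\emph{Piecewise monomiality can fail for $\rho=r(x)$.} Let $X$ be the product of the circle $|T|=1$ and of the closed unit disk $S$ with coordinate $\lambda$. Consider $T\,dy/dT=\lambda y$. For $0\leq\delta\leq1$ let $x_\delta$ be the point given by the Gauss seminorm with $|T|=1$ and $|\lambda|=\delta$. Then $r(x_\delta)=1$, and $\cR(x_\delta)=e^{-g(\delta)}$ by \eqref{kummer}. A function which is piecewise monomial near $x_0$ is constant along the path $\delta\mapsto x_\delta$ for small $\delta$. So $\cR$ is not piecewise monomial near $x_0$. Thus the finiteness theorems of \cite{Pu,PP,Ke2} do not extend to the solvable points of a family, while continuity does.
\end{exa}

\end{document}
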